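\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Spa{Spa}
\DeclareMathOperator\Ker{Ker}
\def\cO{\mathcal O}
\def\cE{\mathcal E}
\def\cT{\mathcal T}
\def\cZ{\mathcal Z}
\def\bP{\mathbb P}
\def\bA{\mathbb A}
\def\Qp{\mathbb Q_p}
\def\Cp{\mathbb C_p}
\def\Xad{X^{\mathrm{ad}}}
\def\dR{_{\mathrm{dR}}}
\def\cris{_{\mathrm{cris}}}
\def\norm#1{\lVert#1\rVert}

\begin{document}

\title{Weak approximation on the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Z$ be a smooth projective rationally connected variety over the
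function field of the Fargues--Fontaine curve, and assume that $Z$ has a
rational point. We show that $Z$ satisfies weak approximation at all
places of good reduction. Weak approximation holds at every place if $Z$
is defined over the underlying $p$-adic field, or is a complete
intersection of low degree. The proof attaches rational curves to a
section. Each of them lowers the dimension of the Banach--Colmez space of
obstructions, and Newton's method applies once this dimension is zero.
\end{abstract}

\section*{Introduction}

Let $X$ be the Fargues--Fontaine curve attached to a finite extension $E$
of $\Qp$ and to an algebraically closed perfectoid field $F$ of
characteristic~$p$. Let $M$ be its function field. The completion $M_x$
of $M$ at a closed point $x$ is one of Fontaine's fields $B\dR$, and we
give it the topology of its discrete valuation. A variety $Z$ over $M$
satisfies \emph{weak approximation} at a finite set $S$ of closed points
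if $Z(M)$ is dense in $\prod_{x\in S}Z(M_x)$.

For the function field of a complex curve, Hassett and Tschinkel
conjectured that all smooth projective rationally connected varieties
have this property. Work on this question includes the following:
\begin{itemize}
\item Koll\'ar, Miyaoka and Mori \cite{KMM} prescribed the values of a
section at places of good reduction, by smoothing combs;
\item Hassett and Tschinkel treated jets of any order at these places
\cite{HT06}, and then certain places of bad reduction \cite{HT08};
\item Roth and Starr \cite{RS} related weak approximation to
$R$-equivalence over the completions;
\item recently, Du, Guo and Xie \cite{DGX} obtained approximation theorems
for rationally connected fibrations by complex analytic gluing, and Wu
\cite{Wu} considered real curves.
\end{itemize}
We study the same question over $M$. The classical arguments use an
algebraic parameter space of curves, or a complex structure, and neither
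is available here: $X$ is not of finite type over a field, and its closed
points have infinite degree over~$E$. The closest result on $X$ is the
Jacobian criterion of Fargues and Scholze \cite[\S IV.4]{FS}. It shows
that a space of sections is cohomologically smooth where the vertical
tangent bundle has positive slopes. In a related direction, Howe and Li
\cite{HL} describe intersections of Banach--Colmez spaces with analytic
manifolds. Neither result produces sections with prescribed jets, and we
know of no earlier approximation theorem for general rationally connected
varieties over~$M$.

Let $Z$ be smooth, projective and rationally connected over $M$, and let
$s\in Z(M)$. Our main result (Theorem~\ref{thm:main}) is that a family
$(y_x)\in\prod_{x\in S}Z(M_x)$ lies in the closure of $Z(M)$ as soon as
each $y_x$ is $R$-equivalent to~$s$. We deduce weak approximation at
places of good reduction. We also deduce it at all places if $Z$ comes
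from $E$, or if $Z$ is a complete intersection in $\bP^N$ with
$\sum d_i^2\leq N$ (Theorem~\ref{thm:WA}). No further hypothesis on $F$ is
needed. For $F=\Cp^\flat$, we obtain a non-linear form of the
surjectivity of
\[ (B^+\cris)^{\varphi=p^m}\longrightarrow B^+\dR/t^m . \]
Namely, on a smooth projective rationally connected $\Qp$-variety with a
rational point, each point modulo $t^m$ lifts to an exact point whose
homogeneous coordinates are crystalline periods of a single slope
(Corollary~\ref{cor:periods}).

This falls short of the full analogue of the Hassett--Tschinkel
conjecture in two respects. We assume that $Z(M)$ is not empty. Moreover,
at an arbitrary place of bad reduction, we only reach those
$R$-equivalence classes which contain a global point.

The use of rational curves to make a normal bundle positive is due to
\cite{KMM} and to Graber, Harris and Starr \cite{GHS}, and the use of
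$R$-equivalence follows \cite{RS}. In place of the smoothing of combs, we
choose local coordinates on $Z$ whose first coordinate lines are rational
curves. The first coordinate of a section may then have a pole. The
gluing of such local sections is an analytic equation between $E$-Banach
spaces, whose linear part is the \v Cech differential of a vector bundle
$\cT$ on~$X$ (Proposition~\ref{prop:glue}). The obstructions lie in
$H^1(X,\cT)$. This space is infinite-dimensional over $E$ unless it is
zero, but it has a finite dimension in the sense of Colmez \cite{Col}, and
we argue by induction on that dimension (Lemma~\ref{lem:drop}).

\section{The curve and its vector bundles}

\subsection{Affinoid covers}

Let $\pi$ be a uniformizer of $E$ and $\mathbb F_q\subset F$ be its
residue field. Let $\varpi$ be a pseudo-uniformizer of $F$, and put
\[ Y=\Spa W_{\cO_E}(\cO_F)\smallsetminus V(\pi[\varpi]),\qquad
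   \Xad=Y/\varphi^{\mathbb Z}. \]
The space $Y$ has a radius function with values in $]0,\infty[$, which
$\varphi$ multiplies by~$q$. Each compact interval $I$ with rational
endpoints defines an affinoid open subset $Y_I$. We use the following
known results.

\begin{thm}[\cite{FF,Ked,KL}; see also {\cite[Chapter~II]{FS}}]
\label{thm:known}\leavevmode
\begin{enumerate}
\item The scheme $X$ is integral, noetherian, regular and of dimension
one, and has infinitely many closed points. Their residue fields $C_x$ are
complete algebraically closed extensions of~$E$.
\item Every vector bundle on $X$ is a direct sum of stable bundles
$\cO(\lambda)$ of slopes $\lambda\in\mathbb Q$. We have
$H^1(X,\cO(\lambda))=0$ for $\lambda\geq0$.
\item If $U\subset Y$ is an affinoid open subset, then the Banach
$E$-algebra $\cO(U)$ is a finite product of principal ideal domains, and
its maximal ideals are the classical points of~$U$. Vector bundles on $U$
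have no higher cohomology. Each classical point of $Y$ is the zero locus
of an element of $W_{\cO_E}(\cO_F)$.
\item There is a morphism of locally ringed spaces $\Xad\to X$ which
identifies classical points with closed points, as well as their completed
local rings. It induces an equivalence between the categories of vector
bundles, which preserves cohomology.
\end{enumerate}
\end{thm}

For a closed point $x$, we write $\cO_x$ for the local ring of $\Xad$
at~$x$, and $\xi_x$ for an equation of a lift of $x$ to~$Y$. The local
rings of an analytic adic space are henselian. By (3), $\cO_x$ is
therefore a henselian discrete valuation ring, with uniformizer $\xi_x$
and residue field~$C_x$. Its fraction field
\[ L_x=\varinjlim_{D\ni x}\cO(D)[1/\xi_x] \]
contains $M$, and the completion of $L_x$ is~$M_x$. For $U$ as in (3),
there is a canonical morphism $\Spec\cO(U)\to X$, so that an $X$-scheme
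has points with values in $\cO(U)$-algebras.

\begin{lem}\label{lem:cover}
Let $\Sigma$ be a finite set of closed points, each given with a
neighbourhood in $\Xad$. There is an open cover of $\Xad$ by affinoids
$U_0$, $U_1$ and $D_x$, for $x\in\Sigma$, each isomorphic to an open subset
of $Y$, such that:
\begin{enumerate}
\item $D_x$ contains $x$ and lies in the given neighbourhood of $x$;
\item $U_0$ and $U_1$ do not meet $\Sigma$;
\item $U_1$ and the $D_x$ are pairwise disjoint, and their intersections
with $U_0$ are affinoid.
\end{enumerate}
\end{lem}

\begin{proof}
Choose positive rationals $a<b<qa$ such that every $x\in\Sigma$ has a lift
whose radius lies in $]a,b[$, and let $\xi_x$ be an equation of this lift.
The affinoids $Y_{[a,b]}$ and $U_1=Y_{[b,qa]}$ embed in $\Xad$ and cover
it. Their intersection is $Y_{[a,a]}\sqcup Y_{[b,b]}$. Inside $Y_{[a,b]}$,
put
\[ D_x=\{|\xi_x|\leq|\pi|^k\},\qquad
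   U_0=\{|\xi_x|\geq|\pi|^k\text{ for all }x\in\Sigma\}. \]
As $k$ grows, the rational subsets $D_x$ decrease and have intersection
$\{x\}$. By compactness of the constructible topology, they form a basis
of neighbourhoods of~$x$. Any large enough $k$ is thus suitable.
\end{proof}

\subsection{The dimension of the obstruction space}

Write a vector bundle on $X$ as $\cE=\cE^+\oplus\cE^-$, where $\cE^+$ has
slopes $\geq0$ and $\cE^-$ has slopes $<0$. We define
\[ \delta(\cE)=-\deg\cE^-\in\mathbb N . \]
This integer is the dimension of the Banach--Colmez space $H^1(X,\cE)$. We
only need to know that $\delta(\cE)=0$ implies $H^1(X,\cE)=0$.

Let $\ell$ be a line in the fibre $\cE(x)=\cE\otimes C_x$. We denote by
$\cE[\ell]$ the bundle of those rational sections of $\cE$ which are
regular outside $x$, and have at most a simple pole at $x$, with polar
part in~$\ell$. It contains $\cE$ with colength one.

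\begin{lem}\label{lem:drop}
Assume that $\delta(\cE)>0$, and let $x$ be any closed point. Then
$\cE^+(x)$ is a proper subspace of $\cE(x)$, and
$\delta(\cE[\ell])<\delta(\cE)$ for every line $\ell$ which is not
contained in~$\cE^+(x)$.
\end{lem}

\begin{proof}
The first assertion holds because $\cE^-\neq0$. Since
$\ell\not\subset\cE^+(x)$, the subsheaf $\cE^+$ is saturated in
$\cE[\ell]$. The quotient $\mathcal G=\cE[\ell]/\cE^+$ is a vector bundle
which contains $\cE^-$ with colength one.

Let $\mathcal Q=\cE[\ell]^-$. Every map $\cE^+\to\mathcal Q$ is zero, for
reasons of slopes. Hence $\mathcal Q=\mathcal G/\mathcal K$ for a subbundle
$\mathcal K$. If $\mathcal K\neq0$, then $\mathcal K\cap\cE^-$ is a
non-zero subsheaf of $\cE^-$, so that its degree is at most $-1$. In all
cases we get $\deg\mathcal K\leq0$, and therefore
\[ \deg\mathcal Q\geq\deg\mathcal G=\deg\cE^-+1. \qedhere \]
\end{proof}

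\section{Deforming a section}

\subsection{Charts and Newton's method}

Let $A$ be a Banach $E$-algebra and $v=(v_1,\dots,v_n)$ be variables. We
write
\[ A\{v\}=\varinjlim_k A\langle\pi^{-k}v\rangle \]
for the ring of convergent power series. The $v_i$ lie in its Jacobson
radical. A point with values in $A\{v\}$ of a finitely presented
$A$-scheme is defined at a finite stage of this limit, and so is an
equality between two such points. Both may thus be evaluated at all small
enough elements of~$A^n$.

We use Hensel's lemma in the following form. Consider a square polynomial
system
\begin{equation}\label{eq:hensel}
w=\Lambda(v)+P(v,w)
\end{equation}
over $A$, where $\Lambda$ is linear and $P$ has only terms of degree
$\geq2$. It has a unique solution $w(v)$ in formal power series without
constant term, and this solution is convergent. Indeed, the right-hand
side is a contraction of a small ball about the origin over
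$A\langle\pi^{-k}v\rangle$, once $k$ is large.

An affine scheme which is \'etale over $\bA^n$, and has a section above
the origin, is defined by a system \eqref{eq:hensel}. To see this, take a
presentation by $r$ equations in $r$ additional variables with invertible
Jacobian matrix. Translate the section to $w=0$, and multiply the
equations by the inverse of the Jacobian matrix at the section.

\begin{lem}\label{lem:chart}
Assume that $A$ is a finite product of principal ideal domains. Let
$\cZ\subset\bP^N_A$ be a closed subscheme, smooth of relative dimension
$n$, and let $s\in\cZ(A)$. There is $\gamma\in\cZ(A\{v\})$ such that:
\begin{enumerate}
\item $\gamma(0)=s$, and $d\gamma:A^n\to s^*T_{\cZ/A}$ is an isomorphism;
\item if $A'$ is a Banach $A$-algebra and $\gamma'\in\cZ(A'\{z\})$ satisfies
$\gamma'(0)=s$, then $\gamma'=\gamma\circ g$ for some $g\in A'\{z\}^n$ with
$g(0)=0$.
\end{enumerate}
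\end{lem}

We call such a $\gamma$ a \emph{chart} at~$s$.

\begin{proof}
The line bundle $s^*\cO(1)$ is trivial, so that some linear form with
coefficients in $A$ is invertible along~$s$. Hence $s$ lies in an affine
open subset $V$ of~$\cZ$. Choose functions $c_1,\dots,c_n$ in the ideal of
$s$ which give a basis of its conormal module. After inverting a function
which is equal to $1$ along $s$, the map $c:V\to\bA^n_A$ is \'etale.
Hensel's lemma gives $\gamma$ such that $\gamma(0)=s$ and $c\circ\gamma=v$.
This proves~(1).

The point $\gamma'$ factors through $V$, since the $z_i$ lie in the
Jacobson radical. Put $g=c\circ\gamma'$. Then $\gamma'$ and $\gamma\circ g$
are two lifts of $g$ along the \'etale map $c$, and they agree at $z=0$.
They agree modulo every power of $(z)$, and are therefore equal.
\end{proof}

\begin{lem}\label{lem:newton}
Let $V$, $W$ be Banach spaces over $E$, and let $L:V\to W$ be a continuous
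linear surjection. Let $Q$ be a map from a neighbourhood of $0$ in $V$ to
$W$, such that $Q(0)=0$ and
\[ \norm{Q(v)-Q(v')}\leq C\max(\norm v,\norm{v'})\norm{v-v'}. \]
Let $u\in\Ker L$. For all small enough $\lambda\in E$, the map $L+Q$ has a
zero $v_\lambda$ such that $\norm{v_\lambda-\lambda u}=O(|\lambda|^2)$.
\end{lem}

\begin{proof}
By the open mapping theorem, there is $c>0$ such that each $w\in W$ has a
preimage of norm at most $c\norm w$. Put $\Psi=L+Q$ and $v_0=\lambda u$, so
that $\norm{\Psi(v_0)}\leq C\norm{v_0}^2$. Define $v_{k+1}=v_k-h_k$, where
$Lh_k=\Psi(v_k)$ and $\norm{h_k}\leq c\norm{\Psi(v_k)}$. Then
$\Psi(v_{k+1})=Q(v_{k+1})-Q(v_k)$. If $\rho=cC\norm{v_0}<1$, we obtain by
induction $\norm{v_k}\leq\norm{v_0}$ and
$\norm{h_k}\leq\rho^{k+1}\norm{v_0}$. The limit of the $v_k$ is the
required zero.
\end{proof}

\subsection{Coordinates along a rational curve}

From now on, $Z\subset\bP^N_M$ is a smooth projective variety of dimension
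$n\geq1$, and $\cZ$ is its closure in $\bP^N_X$. We fix $s\in Z(M)$, and
also write $s$ for its extension to a section of $\cZ\to X$. Recall that a
map $f$ from $\bP^1$ to a smooth variety is \emph{free} if the pull-back of
the tangent bundle is globally generated, and \emph{very free} if this
pull-back is ample.

\begin{df}
A \emph{tooth} at a closed point $x$ is a free map
$f:\bP^1_{L_x}\to Z_{L_x}$ such that $f(0)=s$ and $f'(0)\neq0$. It is
\emph{integral} if $\cZ$ is smooth above $x$ and $f$ extends to a map
$\bP^1_{\cO_x}\to\cZ$ whose special fibre is free and has non-zero
derivative at~$0$.
\end{df}

Let $z_1$ be the coordinate of $\bP^1$, and put $z'=(z_2,\dots,z_n)$.

\begin{lem}\label{lem:tooth}
Let $f$ be a tooth at $x$, and write $\xi=\xi_x$. There are an affinoid
neighbourhood $D$ of $x$ and a morphism over $X$
\[ \Phi:\bP^1_{\cO(D)\{z'\}[1/\xi]}\longrightarrow\cZ \]
with the following properties.
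\begin{enumerate}
\item We have $\Phi(z_1,0)=f(z_1)$, and the differential at the origin
\[ d\Phi:\cO(D)[1/\xi]^n\longrightarrow s^*T_{\cZ/X}\otimes\cO(D)[1/\xi] \]
is an isomorphism.
\item Let $\Omega$ be a neighbourhood of $f(\infty)$ in $Z(M_x)$. There is
$m\geq1$ such that, for every affinoid neighbourhood $D'\subset D$ of $x$,
we have $\Phi(z_1,z')\in\Omega$ whenever $z_1\in\cO(D')[1/\xi]$ has a pole
of order $m$ at $x$ and $z'\in(\xi^m\cO(D'))^{n-1}$ has small enough norm.
\item If $f$ is integral, then $\Phi$ may be chosen over $\cO(D)\{z'\}$,
with $d\Phi$ an isomorphism over~$\cO(D)$.
\end{enumerate}
\end{lem}

\begin{proof}
We work over $L_x$, or over $\cO_x$ if $f$ is integral. Let $H$ be the
scheme of maps from $\bP^1$ to~$\cZ$. Since $f$ is free, the evaluation
$e:H\to\cZ$ at $0$ is smooth at~$f$ \cite[II.3.5]{Kol96}. Choose \'etale
coordinates $c_1,\dots,c_n$ on $\cZ$, centred at $s$, such that
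$dc_1(f'(0))$ is a unit. The map
\[ (c_2,\dots,c_n)\circ e:\ \{c_1\circ e=0\}\longrightarrow\bA^{n-1} \]
is smooth at $f$. Cutting its source by further coordinates, we obtain an
affine locally closed subscheme $T\subset H$ which contains $f$ and is
\'etale over $\bA^{n-1}$. The evaluation map $\bP^1\times T\to\cZ$ is
\'etale at $(0,f)$. Indeed, its differential sends the standard basis to
$f'(0),\partial/\partial c_2,\dots,\partial/\partial c_n$.

Present $T$ by a system $w=\Lambda(v)+P(v,w)$ as in \eqref{eq:hensel}, with
$f$ at the origin. All these data descend to $\cO(D)[1/\xi]$ for a small
enough $D$, and to $\cO(D)$ if $f$ is integral. Choose $a\geq0$ such that
the coefficients of $\Lambda$ and $P$ lie in $\xi^{-a}\cO(D)$, with $a=0$
in the integral case. The substitution $v=\xi^{2a}z'$, $w=\xi^aw'$ turns
the system into
\[ w'=\xi^a\Lambda(z')+\xi^{-a}P(\xi^{2a}z',\xi^aw'), \]
whose coefficients lie in $\cO(D)$. Its solution $w'(z')$ has entries in
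$\cO(D)\{z'\}$. It defines a point $\tau(z')$ of $T$ with values in
$\cO(D)\{z'\}[1/\xi]$, or in $\cO(D)\{z'\}$ in the integral case. Let $\Phi$
be the corresponding map from~$\bP^1$. Then (1) and (3) hold.

The series $w'(z')$ has no constant term. If the entries of $z'$ lie in
$\xi^m\cO(D')$, so do all the coordinates $(v,w)$ of $\tau(z')$. Under the
hypotheses of (2), the point $(z_1,\tau(z'))$ therefore tends to
$(\infty,f)$ in $(\bP^1\times T)(M_x)$ as $m\to\infty$, uniformly in $D'$,
$z_1$ and~$z'$. Assertion (2) follows from the continuity of the
evaluation map.
\end{proof}

\subsection{Gluing}

Let $\Sigma$ be a finite set of closed points such that $\cZ$ is smooth
over $X\smallsetminus\Sigma$. For each $x\in\Sigma$, suppose given a tooth
$f_x$, a map $\Phi_x$ as in Lemma~\ref{lem:tooth}, and integers
$m_x,k_x\geq0$. Since $X$ is a Dedekind scheme, there is a unique vector
bundle $\cT$ on $X$ which is equal to $s^*T_{\cZ/X}$ outside $\Sigma$, and
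whose completed stalk at $x\in\Sigma$ is the lattice
\begin{equation}\label{eq:lattice}
d\Phi_x\Bigl(\xi_x^{-m_x}\widehat\cO_x\oplus
   \bigl(\xi_x^{k_x}\widehat\cO_x\bigr)^{n-1}\Bigr).
\end{equation}
Let $r_x:\cT(x)\to C_x$ be the non-zero linear form given by the coefficient
of $\xi_x^{-m_x}$ in the first coordinate.

\begin{prop}\label{prop:glue}
Assume that $H^1(X,\cT)=0$. Let $S\subset\Sigma$, and let $u\in H^0(X,\cT)$
satisfy $r_x(u)\neq0$ for all $x\in S$. Then there are affinoid
neighbourhoods $D_x$ of the points of $\Sigma$, and a point $s'\in Z(M)$
whose restriction to $\cO(D_x)[1/\xi_x]$ is $\Phi_x(z_{x,1},z'_x)$, where
\[ z_{x,1}\in\xi_x^{-m_x}\cO(D_x),\qquad
   z'_x\in\bigl(\xi_x^{k_x}\cO(D_x)\bigr)^{n-1}. \]
Moreover, $z_{x,1}$ has order exactly $-m_x$ at each $x\in S$, and the
$z'_x$ may be taken arbitrarily small.
\end{prop}

\begin{proof}
Choose a cover as in Lemma~\ref{lem:cover}, with $D_x$ small enough for
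$\Phi_x$ to be defined over it. Put $W_1=U_0\cap U_1$ and
$W_x=U_0\cap D_x$. For $i=0,1$, choose a chart $\gamma_i$ at $s$ over
$\cO(U_i)$. Define Banach spaces
\begin{gather*}
V_i=\cO(U_i)^n,\qquad
V_x=\xi_x^{-m_x}\cO(D_x)\oplus\bigl(\xi_x^{k_x}\cO(D_x)\bigr)^{n-1},\\
V=V_0\oplus V_1\oplus\bigoplus_{x\in\Sigma}V_x,\qquad
W=\cO(W_1)^n\oplus\bigoplus_{x\in\Sigma}\cO(W_x)^n,
\end{gather*}
where the norm of $V_x$ is transported from $\cO(D_x)^n$. A small element
$(v_0,v_1,(z_x))$ of $V$ defines points
\begin{equation}\label{eq:local}
\gamma_i(v_i)\in\cZ(\cO(U_i)),\qquad
\Phi_x(z_x)\in\cZ\bigl(\cO(D_x)[1/\xi_x]\bigr).
\end{equation}
The pole of $z_{x,1}$ causes no difficulty, because $\Phi_x$ is defined on
all of $\bP^1$ in its first variable.

The function $\xi_x$ is invertible on $W_x$. Thus $\Phi_x$ gives a point of
$\cZ$ with values in $\cO(W_x)\{z_1,z'\}$, equal to $s$ at the origin. By
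Lemma~\ref{lem:chart}, we may write $\Phi_x=\gamma_0\circ g_x$ over $W_x$,
and likewise $\gamma_1=\gamma_0\circ g_1$ over~$W_1$. Consider the map
\[ \Psi(v_0,v_1,(z_x))=
 \Bigl(v_0|_{W_1}-g_1(v_1|_{W_1}),\
       \bigl(v_0|_{W_x}-g_x(z_x|_{W_x})\bigr)_x\Bigr) \]
from a neighbourhood of $0$ in $V$ to~$W$. At any small enough zero of
$\Psi$, the points \eqref{eq:local} agree on the overlaps. The restriction
maps are continuous, and $g_1$ and the $g_x$ are convergent power series
without constant term. Hence $\Psi=L+Q$, where $L$ is continuous and linear
and $Q$ satisfies the estimate of Lemma~\ref{lem:newton}.

The maps $d\gamma_i$ and $d\Phi_x$ identify $V_i$ with $\cT(U_i)$ and $V_x$
with $\cT(D_x)$. For $V_x$, this holds because the two $\cO(D_x)$-lattices
agree after inverting $\xi_x$, and after completing at $x$ by
\eqref{eq:lattice}. Similarly, $d\gamma_0$ identifies $W$ with the sum of
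the spaces of sections of $\cT$ on the overlaps. By the chain rule, $L$ is
then the \v Cech differential of~$\cT$. Our cover is acyclic and has no
triple intersections. By Theorem~\ref{thm:known}~(4), the kernel and
cokernel of $L$ are $H^0(X,\cT)$ and $H^1(X,\cT)=0$.

Lemma~\ref{lem:newton} now gives zeros $\lambda u+O(|\lambda|^2)$ of~$\Psi$.
The form $r_x$ is continuous on $V_x$. For $x\in S$, its value at such a
zero is $\lambda r_x(u)+O(|\lambda|^2)$, which does not vanish when
$\lambda\neq0$ is small. This means that $z_{x,1}$ has order exactly~$-m_x$.

It remains to algebraize the points \eqref{eq:local}. Since $\cZ$ is
projective and $\cO(D_x)$ is a product of principal ideal domains,
$\Phi_x(z_x)$ extends to a point with values in $\cO(D_x)$. The pull-backs
of $\cO_{\bP^N}(1)$ and of the homogeneous coordinates then glue to a line
bundle on $\Xad$ with $N+1$ generating sections. By
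Theorem~\ref{thm:known}~(4), they come from a line bundle on $X$ with $N+1$
sections, which generate it at every closed point. We obtain a section
$s':X\to\bP^N_X$ which induces the points \eqref{eq:local}. As
$\Spec\cO(U_0)\to X$ is dominant, $s'$ lands in~$\cZ$.
\end{proof}

\section{Weak approximation}

\subsection{Existence of teeth}

We now assume that $Z$ is geometrically rationally connected. Two points
of $Z(K)$, for a field $K\supset M$, are \emph{$R$-equivalent} if they are
joined by a chain of maps $\bP^1_K\to Z_K$, meeting at images of
$K$-points. We use two known results.

\begin{thm}\label{thm:curves}
Let $V$ be a smooth projective geometrically rationally connected variety
over a field $K$ of characteristic zero, and let $y,y'\in V(K)$ be
points, possibly equal. There is a very free map $f:\bP^1_K\to V$ with
$f(0)=y$ and $f(\infty)=y'$ in each of the following cases:
\begin{enumerate}
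\item $K$ is algebraically closed \textup{(\cite{KMM},
\cite[IV.3.9]{Kol96})};
\item $K$ is complete for a discrete valuation, and $y$ and $y'$ are
$R$-equivalent \textup{(Koll\'ar \cite{Kol99,Kol04}; this holds over any
large field)}.
\end{enumerate}
\end{thm}

Let $H_y$ be the scheme of very free maps $f:\bP^1\to V$ such that
$f(0)=y$. For such a map, $H^1(\bP^1,f^*T_V(-2))=0$. Therefore $H_y$ is
smooth, and the morphism
\begin{equation}\label{eq:derivative}
H_y\longrightarrow T_yV,\qquad f\longmapsto f'(0)
\end{equation}
is smooth. In particular, it is dominant on each component of~$H_y$.

\begin{lem}\label{lem:integral}
Assume that $\cZ$ is smooth above $x$, with rationally connected fibre.
Let $P$ be a proper subspace of $T_{s(x)}\cZ_x$. There is an integral tooth
at $x$ whose derivative at $0$ reduces to a vector outside~$P$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:curves}~(1) and \eqref{eq:derivative}, there is a very
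free map $f_0:\bP^1_{C_x}\to\cZ_x$ with $f_0(0)=s(x)$ and $f_0'(0)\notin P$.
The $\cO_x$-scheme of maps $\bP^1\to\cZ$ sending $0$ to $s$ is smooth at $f_0$. Since $\cO_x$ is henselian, $f_0$ lifts to~$\cO_x$.
\end{proof}

\begin{lem}\label{lem:target}
Let $y\in Z(M_x)$ be $R$-equivalent to $s$, and let $\Omega$ be an open
neighbourhood of~$y$. There is a tooth $f$ at $x$ such that
$f(\infty)\in\Omega$.
\end{lem}

\begin{proof}
Let $H_s$ be as above, for the variety $Z$ over~$M$. By
Theorem~\ref{thm:curves}~(2), the condition $f(\infty)\in\Omega$ defines a
non-empty open subset of $H_s(M_x)$. Since \eqref{eq:derivative} is smooth,
this remains so after adding the condition $f'(0)\neq0$. The valued field
$L_x$ is henselian and dense in $M_x$. Using \'etale coordinates on the
smooth variety $H_s$ and Hensel's lemma, we see that $H_s(L_x)$ is dense in
$H_s(M_x)$. It therefore meets our open subset.
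\end{proof}

\subsection{Approximation in an $R$-equivalence class}

\begin{thm}\label{thm:main}
Let $Z$ be a smooth projective geometrically rationally connected variety
over $M$, let $s\in Z(M)$, and let $S$ be a finite set of closed points
of~$X$. For each $x\in S$, let $y_x\in Z(M_x)$ be $R$-equivalent to $s$
over~$M_x$. Then $(y_x)$ lies in the closure of $Z(M)$ in
$\prod_{x\in S}Z(M_x)$.
\end{thm}

\begin{proof}
We may assume that $n=\dim Z\geq1$. We enlarge $S$, taking $y_x=s$ at the
new points, so that $\cZ$ is smooth with rationally connected fibres over
$X\smallsetminus S$. Let $\Omega_x$ be an open neighbourhood of~$y_x$.

For each $x\in S$, Lemma~\ref{lem:target} gives a tooth $f_x$ such that
$f_x(\infty)\in\Omega_x$. Choose $\Phi_x$ by Lemma~\ref{lem:tooth}, and let
$m_x=k_x$ be the integer attached to $\Omega_x$ by part (2) of that lemma.
These data define a vector bundle $\cT_0$ by \eqref{eq:lattice}. Put
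$\cE_0=\cT_0(-S)$, where $S$ is viewed as a reduced divisor.

Suppose that $\delta(\cE_0)>0$, and choose a closed point $x\notin S$. The
fibre $\cE_0(x)$ is $T_{s(x)}\cZ_x$. By Lemma~\ref{lem:integral}, there is
an integral tooth at $x$ whose tangent line $\ell$ is not contained in
$\cE_0^+(x)$. Add this tooth to our data, with $\Phi_x$ as in
Lemma~\ref{lem:tooth}~(3), $m_x=1$ and $k_x=0$. This replaces $\cT_0$ by
$\cT_0[\ell]$, and $\cE_0$ by $\cE_0[\ell]$. By Lemma~\ref{lem:drop}, the
integer $\delta$ decreases.

Repeat this construction at a new point each time. After at most
$\delta(\cE_0)$ steps, we have teeth at a finite set $\Sigma\supset S$ whose
bundle $\cT$ satisfies $H^1(X,\cT(-S))=0$. The exact sequence
\[ 0\longrightarrow\cT(-S)\longrightarrow\cT\longrightarrow
   \bigoplus_{x\in S}\cT(x)\longrightarrow0 \]
shows that $H^1(X,\cT)=0$, and that some $u\in H^0(X,\cT)$ satisfies
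$r_x(u)\neq0$ for all $x\in S$. Let $s'\in Z(M)$ be given by
Proposition~\ref{prop:glue}. At each $x\in S$ we have
$s'=\Phi_x(z_{x,1},z'_x)$, where $z_{x,1}$ has a pole of order $m_x$ and
$z'_x$ is small and divisible by~$\xi_x^{m_x}$. By the choice of $m_x$, the
point $s'$ lies in~$\Omega_x$.
\end{proof}

\subsection{Places of good and of bad reduction}

We say that $Z$ has \emph{good reduction} at $x$ if $Z_{M_x}$ has a smooth
projective model over~$\widehat\cO_x$. The next lemma is standard; compare
\cite{Kol04,HT08}.

\begin{lem}\label{lem:Rtrivial}
Assume that $Z_{M_x}$ has a smooth quasi-projective model $\mathcal U$ over
$\widehat\cO_x$ such that $\mathcal U(\widehat\cO_x)=Z(M_x)$. Assume also
that any two closed points of its special fibre are the values at $0$ and
$\infty$ of a very free map to that fibre. Then all points of $Z(M_x)$ are
$R$-equivalent. These hypotheses hold if $Z$ has good reduction at~$x$.
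\end{lem}

\begin{proof}
Let $y,y'\in\mathcal U(\widehat\cO_x)$, and let $f_0$ be a very free map
joining their reductions. The evaluation at $(0,\infty)$, from the scheme
of maps $\bP^1\to\mathcal U$ to $\mathcal U\times\mathcal U$, is smooth
at~$f_0$. By Hensel's lemma, $f_0$ lifts to a map joining $y$ to~$y'$.

The special fibre of a smooth projective model is rationally chain
connected by specialization. It is rationally connected because $C_x$ has
characteristic zero \cite[IV.3.10]{Kol96}, and
Theorem~\ref{thm:curves}~(1) applies to it.
\end{proof}

\begin{thm}\label{thm:WA}
Let $Z$ be a smooth projective geometrically rationally connected variety
over $M$ such that $Z(M)\neq\emptyset$.
\begin{enumerate}
\item Weak approximation holds at any finite set of places which satisfy
the hypotheses of Lemma~\ref{lem:Rtrivial}, and in particular at places of
good reduction. The set $Z(M)$ is Zariski dense in~$Z$.
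\item If $Z$ is obtained by base change from $E$, then weak approximation
holds at every finite set of places.
\item The same is true if $Z\subset\bP^N_M$ is a complete intersection of
degrees $d_1,\dots,d_r$ with $\sum d_i^2\leq N$.
\end{enumerate}
\end{thm}

\begin{proof}
Weak approximation in (1) follows from Theorem~\ref{thm:main} and
Lemma~\ref{lem:Rtrivial}. For a good place $x$, the set $Z(M_x)$ is Zariski
dense by the implicit function theorem, and hence so is $Z(M)$. In
case~(2), every place is good.

For (3), we use Pirutka's theorem \cite{Pir}: $R$-equivalence is trivial on
a smooth complete intersection with $\sum d_i^2\leq N$ over
$\mathbb C(\!(t)\!)$. By Cohen's structure theorem, $M_x$ is isomorphic to
$C_x(\!(t)\!)$. The variety $Z_{M_x}$ and two given points are then defined
over $k(\!(t)\!)$, for some countable algebraically closed subfield $k$
of~$C_x$. Embed $k$ in~$\mathbb C$. The two points are joined by a chain of
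rational curves over $\mathbb C(\!(t)\!)$. The existence of a chain of given
length and degrees is a first-order property, and
$k(\!(t)\!)\subset\mathbb C(\!(t)\!)$ is an elementary extension by the
Ax--Kochen--Ershov theorem. Such a chain therefore exists over $k(\!(t)\!)$,
and so over~$M_x$. We conclude by Theorem~\ref{thm:main}.
\end{proof}

\subsection{Crystalline periods}

Take $E=\Qp$ and $F=\Cp^\flat$. The curve then has a closed point $\infty$
with completed local ring $B^+\dR$ and uniformizer~$t$. We write
$\theta:B^+\dR\to\Cp$ for the reduction map. Every line bundle on $X$ is
isomorphic to some $\cO(d)$. This bundle has no non-zero section if $d<0$,
and $H^0(X,\cO(d))=(B^+\cris)^{\varphi=p^d}$ if $d\geq0$. After trivializing
$\cO(d)$ over $B^+\dR$, the expansion at $\infty$ is the usual inclusion of
this space in~$B^+\dR$ \cite{FF}.

\begin{cor}\label{cor:periods}
Let $V\subset\bP^N_{\Qp}$ be a smooth projective geometrically rationally
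connected variety with $V(\Qp)\neq\emptyset$. Let $m\geq1$ and
$y\in V(B^+\dR/t^m)$. There are an integer $d\geq0$ and elements
\[ a_0,\dots,a_N\in(B^+\cris)^{\varphi=p^d}, \]
not all in $\Ker\theta$, which satisfy all the homogeneous equations of
$V$, and such that $[a_0:\dots:a_N]$ reduces to $y$ modulo~$t^m$.
\end{cor}

\begin{proof}
Since $V$ is smooth, the lifts of $y$ form a non-empty open subset of
$V(B^+\dR)=V(B\dR)$. By Theorem~\ref{thm:WA}~(2), this subset contains a
point of $V(M)$, which extends to a morphism $X\to V$. The pull-back of
$\cO_{\bP^N}(1)$ is some $\cO(d)$ with $d\geq0$. We take for the $a_i$ the
pull-backs of the homogeneous coordinates.
\end{proof}

\begin{thebibliography}{KMM92}

\bibitem[Col02]{Col}
P.~Colmez, \emph{Espaces de Banach de dimension finie},
J. Inst. Math. Jussieu \textbf{1} (2002), 331--439.

\bibitem[DGX26]{DGX}
Y.-H. Du, B.~Guo and S.-Y. Xie, \emph{Algebraic approximation and Oka maps
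for rationally connected fibrations}, arXiv:2609.11883.

\bibitem[FF18]{FF}
L.~Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en
th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem[FS21]{FS}
L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands
correspondence}, arXiv:2102.13459.

\bibitem[GHS03]{GHS}
T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected
varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[HL26]{HL}
S.~Howe and R.~Li, \emph{$\Qp$-analytic intersections of $\Cp$-analytic
manifolds with perfectoid Banach--Colmez spaces}, arXiv:2611.31104.

\bibitem[HT06]{HT06}
B.~Hassett and Yu.~Tschinkel, \emph{Weak approximation over function
fields}, Invent. Math. \textbf{163} (2006), 171--190.

\bibitem[HT08]{HT08}
B.~Hassett and Yu.~Tschinkel, \emph{Approximation at places of bad
reduction for rationally connected varieties}, Pure Appl. Math. Q.
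\textbf{4} (2008), 743--766.

\bibitem[Ked16]{Ked}
K.~S. Kedlaya, \emph{Noetherian properties of Fargues--Fontaine curves},
Int. Math. Res. Not. (2016), 2544--2567.

\bibitem[KL15]{KL}
K.~S. Kedlaya and R.~Liu, \emph{Relative $p$-adic Hodge theory:
foundations}, Ast\'erisque \textbf{371} (2015).

\bibitem[KMM92]{KMM}
J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rationally connected varieties},
J. Algebraic Geom. \textbf{1} (1992), 429--448.

\bibitem[Kol96]{Kol96}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol99]{Kol99}
J.~Koll\'ar, \emph{Rationally connected varieties over local fields},
Ann. of Math. \textbf{150} (1999), 357--367.

\bibitem[Kol04]{Kol04}
J.~Koll\'ar, \emph{Specialization of zero cycles},
Publ. Res. Inst. Math. Sci. \textbf{40} (2004), 689--708.

\bibitem[Pir12]{Pir}
A.~Pirutka, \emph{$R$-equivalence on low degree complete intersections},
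J. Algebraic Geom. \textbf{21} (2012), 707--719.

\bibitem[RS09]{RS}
M.~Roth and J.~Starr, \emph{Weak approximation and $R$-equivalence over
function fields of curves}, preprint, 2009.

\bibitem[Wu26]{Wu}
P.~Wu, \emph{Approximation of sections over real curves},
arXiv:2611.41331.

\end{thebibliography}

\end{document}
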